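\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Sharp volume growth of manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a weighted volume that is monotone on every complete simply
connected Riemannian manifold without conjugate points. As an application,
we prove in all dimensions that the asymptotic volume ratio of such a
manifold exists, is at least one, and equals one only for Euclidean space.
The inequality and its rigidity were known for surfaces and for universal
covers of closed manifolds. We also show that a metric without conjugate
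points which tends uniformly to the Euclidean metric at infinity is flat.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the least possible volume growth of a simply connected
manifold without conjugate points. No curvature bound and no group action is
assumed.

Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension
$n\ge2$ without conjugate points. Equivalently, $M$ is complete and all of its
geodesics are minimizing. Fix $p\in M$, and write
$$r(x)=d(p,x),\qquad B_R=\{x\in M: r(x)<R\},\qquad V(R)=\Vol(B_R).$$
Let $\omega_n$ be the volume of the unit ball of $\R^n$. For $t>0$ we consider
the weighted volume
$$I(t)=\frac{t}{\kappa_n}\int_M\frac{dv}{r\,(t^2+r^2)^{n/2}},\qquad
\kappa_n=\int_{\R^n}\frac{dx}{|x|\,(1+|x|^2)^{n/2}}.$$
On $\R^n$ it is identically $1$. In general it is finite for all $t$ if
\begin{equation}\label{finite}
\int_M\frac{dv}{r(1+r)^n}<\infty,
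\end{equation}
and infinite for all $t$ otherwise. Our basic result is the following.

\begin{theorem}\label{A} (Thm.~\ref{mono})
Let $(M^n,g)$ be complete, simply connected and without conjugate points, and
suppose that \eqref{finite} holds. Then $I(t)$ is nondecreasing and tends to $1$
as $t\to0$. It is strictly increasing unless $M$ is isometric to $\R^n$.
\end{theorem}

When the sectional curvature is nonpositive, G\"unther's comparison theorem
\cite{Gun} shows that $V(R)/R^n$ is itself nondecreasing. The absence of conjugate
points is a much weaker condition. It allows open sets of positive curvature
\cite{Gul}, and small balls there have less than the Euclidean volume. Thus no
pointwise comparison is available, and the Euclidean lower bound can only be
expected at infinity.

Our first and main application is that it does hold there.

\begin{theorem}\label{B} (Thm.~\ref{growth})
Let $(M^n,g)$, $n\ge2$, be complete, simply connected and without conjugate
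points. Then the limit
$$\nu(M)=\lim_{R\to\infty}\frac{V(R)}{\omega_nR^n}$$
exists in $(0,\infty]$ and satisfies $\nu(M)\ge1$. Equality holds if and only if
$M$ is isometric to $\R^n$.
\end{theorem}

It follows from the work of Croke \cite{Cr80} that $V(R)\ge c(n)R^n$, with a
constant $c(n)<\omega_n$. In \cite{Cr92}, Croke obtained the sharp asymptotic
bound and its rigidity when $M$ is the universal cover of a closed manifold.
Without a cocompact group, Bangert and Emmerich \cite{BE} proved that a complete
plane without conjugate points satisfies $\liminf V(R)/\pi R^2\ge1$, with equality
only if it is flat. Their proof builds on the method of E.~Hopf \cite{Ho} and on
the Gauss--Bonnet theorem. As far as we know, the corresponding statement was open
in every dimension $n\ge3$. Theorem \ref{B} settles it.

Theorem \ref{B} does not assume \eqref{finite}. To remove that hypothesis we use a
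local form of the monotonicity, which shows that G\"unther's comparison survives up
to a dimensional factor.

\begin{theorem}\label{C} (Thm.~\ref{relative})
There is a constant $C(n)$ such that on every complete simply connected
$n$-manifold without conjugate points
$$\frac{V(b)}{b^n}\le C(n)\,\frac{V(R)}{R^n}\qquad\text{for all }0<b\le R.$$
\end{theorem}

Letting $b\to0$ recovers the bound $V(R)\ge c(n)R^n$, with a different constant.

The second application concerns rigidity at infinity. A torus without conjugate
points is flat, by Hopf \cite{Ho} for $n=2$ and by Burago and Ivanov \cite{BI} in
general. A metric on $\R^n$ without conjugate points which is Euclidean outside a
compact set is flat, by Green and Gulliver \cite{GG} for $n=2$ and by Croke
\cite{Cr91} in general. Guillarmou, Mazzucchelli and Tzou \cite{GMT} extended this
to metrics which approach the Euclidean one, together with their derivatives, at a
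sufficiently fast polynomial rate. We need neither a rate nor any control of
derivatives.

Call a connected manifold $(M^n,g)$ \emph{$C^0$-asymptotically Euclidean} if it is
the union of a compact set and a closed domain $E$ diffeomorphic to
$\{x\in\R^n:|x|\ge1\}$, on which $g_{ij}(x)\to\delta_{ij}$ as $|x|\to\infty$.

\begin{theorem}\label{D} (Thm.~\ref{AE})
A complete $C^0$-asymptotically Euclidean manifold of dimension $n\ge3$ without
conjugate points is isometric to $\R^n$.
\end{theorem}

The proof of Theorem \ref{A} uses no Jacobi fields. We develop each geodesic into
the plane with respect to $p$, a classical construction of Alexandrov (see
\cite{AKP}). Since the geodesic minimizes, its development turns through an angle
of at most $\pi$ about the origin. From this we obtain a family of functions on the
unit tangent bundle whose integral along each geodesic is nonnegative, and is zero
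in $\R^n$. We then integrate them against the Liouville measure. Averaging over the
geodesic flow is a standard tool in this subject \cite{Ho,Cr80,BI}, and the new
ingredient is the family \eqref{Psi}.

\section{Monotonicity of the weighted volume}

This section contains the proof of Theorem \ref{A}. Here and in Section
\ref{sec3}, $M$ is complete, simply connected and without conjugate points. By the
Cartan--Hadamard theorem each $\exp_x$ is a diffeomorphism. Hence every geodesic is
minimizing, $r^2$ is smooth, and $|\nabla r|=1$ on $M\setminus\{p\}$.

Let $SM$ be the unit tangent bundle, with the Liouville measure
$d\mu=d\sigma\,dv$, where $d\sigma$ is the standard measure on the unit sphere. For
a unit vector $\xi$ at a point other than $p$, let $\alpha\in[0,\pi]$ be its angle
with $\nabla r$. Let $\gamma_\xi$ be the geodesic with $\dot\gamma_\xi(0)=\xi$. It
passes through $p$ only if $\alpha\in\{0,\pi\}$, and such vectors form a null set.

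We allow $R=\infty$, with $B_\infty=M$. A \emph{chord} of $B_R$ is a unit speed
geodesic in $B_R$ defined on a maximal open interval. If $R<\infty$, its length is
at most $2R$. In all cases $r\to R$ at both ends of a chord, because geodesics
minimize.

\begin{lemma}\label{angle}
Every unit speed geodesic $\gamma$ that avoids $p$ satisfies
$$\int_\gamma\frac{\sin\alpha}{r}\,ds\le\pi.$$
\end{lemma}

\begin{proof}
Write $r(s)=r(\gamma(s))$, so that $\dot r=\cos\alpha$. Let $\varphi$ be a
primitive of $(\sin\alpha)/r$. The plane curve $c(s)=r(s)e^{i\varphi(s)}$ is of
class $C^1$, avoids the origin, and has $|\dot c|^2=\dot r^2+r^2\dot\varphi^2=1$.

If the integral exceeds $\pi$, there are $s_1<s_2$ with
$\varphi(s_2)-\varphi(s_1)=\pi$. Then
\begin{align*}
r(s_1)+r(s_2)=|c(s_2)-c(s_1)|&\le s_2-s_1\\
&=d(\gamma(s_1),\gamma(s_2))\le r(s_1)+r(s_2).
\end{align*}
So equality holds throughout, and $c|_{[s_1,s_2]}$ is the straight segment between
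its endpoints. This segment contains the origin, a contradiction.
\end{proof}

For $b>0$ define a function on $SM$ by
\begin{equation}\label{Psi}
\Psi_b=\begin{cases}
-\dfrac{\sin\alpha}{r},&0<r<b,\\[3mm]
\left(\dfrac{b\,|\cos\alpha|}{r\sqrt{r^2-b^2}}-\dfrac{\sin\alpha}{r}\right)_+,&r>b,
\end{cases}
\end{equation}
and $\Psi_b=0$ if $r\in\{0,b\}$. Here $y_+=\max\{y,0\}$. On $\{r>b\}$ we also put
$$Q_b=\left(\frac{\sin\alpha}{r}-\frac{b\,|\cos\alpha|}{r\sqrt{r^2-b^2}}\right)_+.$$
Comparing the squares of the two terms, we see that on $\{r>b\}$
\begin{equation}\label{signs}
\Psi_b>0\iff r\sin\alpha<b,\qquad\quad Q_b>0\iff r\sin\alpha>b.
\end{equation}
By Lemma \ref{angle}, the integral of $\Psi_b$ along a geodesic avoiding $p$ is
well defined in $[-\pi,\infty]$.

\begin{lemma}\label{chord}
Let $0<b<R\le\infty$, and let $\gamma$ be a chord of $B_R$ that avoids $p$. If
$\gamma$ does not meet $B_b$, then $\Psi_b\ge0$ along $\gamma$. If $\gamma$ meets
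$B_b$, then
\begin{equation}\label{chordineq}
\int_\gamma\Psi_b\,ds\ge-2\arcsin\frac bR+\int_{\gamma\cap\{r>b\}}Q_b\,ds.
\end{equation}
In particular, $\int_\gamma\Psi_b\,ds\ge0$ in both cases when $R=\infty$.
\end{lemma}

\begin{proof}
The first assertion is clear from \eqref{Psi}. Suppose that $\gamma$ meets $B_b$.
Where $r(s)\ge b$, put $h(s)=\arccos(b/r(s))$. Where $r(s)>b$ we have
$$|\dot h|=\frac{b\,|\cos\alpha|}{r\sqrt{r^2-b^2}},\qquad
\Psi_b=|\dot h|-\frac{\sin\alpha}{r}+Q_b.$$
Therefore
\begin{equation}\label{split}
\int_\gamma\Psi_b\,ds=\int_{\gamma\cap\{r>b\}}|\dot h|\,ds
-\int_{\gamma\cap\{r\ne b\}}\frac{\sin\alpha}{r}\,ds
+\int_{\gamma\cap\{r>b\}}Q_b\,ds.
\end{equation}
Between the initial end of $\gamma$ and the first time at which $r=b$, the function
$h$ passes from $\arccos(b/R)$ to $0$. After the last such time it returns from $0$
to $\arccos(b/R)$. So the first term on the right of \eqref{split} is at least
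$$2\arccos\frac bR=\pi-2\arcsin\frac bR.$$
The second integral is at most $\pi$ by Lemma \ref{angle}. This proves
\eqref{chordineq}.
\end{proof}

To integrate Lemma \ref{chord} we use a form of Santal\'o's formula. Let $SB_R$ be
the part of $SM$ over $B_R$. For $\xi\in SB_R$, let $T_\xi\ni0$ be the interval on
which $\gamma_\xi$ is a chord of $B_R$, and put
$$w(\xi)=e^{-r(\gamma_\xi(0))}\Big/\int_{T_\xi}e^{-r(\gamma_\xi(s))}\,ds.$$
The denominator is finite because $r(\gamma_\xi(s))\ge|s|-r(\gamma_\xi(0))$. Thus
$w>0$, and $w$ has integral $1$ along each chord. The map
$(\xi,s)\mapsto(\dot\gamma_\xi(s),-s)$ is an involution of the open set
$\{(\xi,s):\xi\in SB_R,\ s\in T_\xi\}$, and it preserves $d\mu\,ds$ by Liouville's
theorem. Hence, for every integrable function $F$ on $SB_R$,
\begin{equation}\label{santalo}
\begin{split}
\int_{SB_R}F\,d\mu
&=\int_{SB_R}\int_{T_\xi}F(\xi)\,w(\dot\gamma_\xi(s))\,ds\,d\mu(\xi)\\
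&=\int_{SB_R}w(\xi)\left(\int_{T_\xi}F(\dot\gamma_\xi(s))\,ds\right)d\mu(\xi).
\end{split}
\end{equation}

Next we show that the integral of $\Psi_b$ is the derivative of a weighted volume.
On $S^{n-1}$ let $\alpha$ be the angle with a fixed axis, and set
$$a_n=\int_{S^{n-1}}\sin\alpha\,d\sigma,\qquad
K(u)=\frac1{(n-1)u}\int_{\{u\sin\alpha<1\}}\sin\alpha\,d\sigma\quad(u>0).$$
Then
\begin{equation}\label{K1}
K(u)\le\frac{a_n}{(n-1)u},\quad\text{with equality for }u\le1.
\end{equation}
The set $\{u\sin\alpha<1\}$ consists, for $u>1$, of two caps of radius
$\arcsin(1/u)$. So there are positive constants $c$ and $C$, depending only on $n$,
with
\begin{equation}\label{K2}
\frac{c}{u(1+u)^n}\le K(u)\le\frac{C}{u(1+u)^n}\qquad\text{for all }u>0.
\end{equation}
Define
$$J_R(b)=\frac1{b^n}\int_{B_R}K\Big(\frac rb\Big)\,dv.$$

\begin{lemma}\label{derivative}
Suppose that $R<\infty$, or that $R=\infty$ and \eqref{finite} holds. Then $\Psi_b$
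is integrable on $SB_R$ for every $b>0$. The function $J_R$ is finite and locally
absolutely continuous on $(0,\infty)$, and for almost every $b$
\begin{equation}\label{Jprime}
J_R'(b)=\frac1{b^n}\int_{SB_R}\Psi_b\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
For functions of $\alpha$ we have $d\sigma=m\sin^{n-2}\alpha\,d\alpha$, where
$m=(n-1)\omega_{n-1}$. For $u\ge1$ put
$$P(u)=\int_0^{\arcsin(1/u)}\sin^{n-1}\alpha\,d\alpha,\qquad\text{so that}\qquad
P'(u)=-\frac{1}{u^{n}\sqrt{u^2-1}}\quad(u>1).$$
By \eqref{Psi} and \eqref{signs}, the integral of $\Psi_b$ over the unit sphere at
a point at distance $r$ from $p$ equals $b^{-1}\psi(r/b)$, where
$$\psi(u)=\begin{cases}
-\dfrac{a_n}{u},&0<u<1,\\[3mm]
2m\left(\dfrac{1}{(n-1)u^n\sqrt{u^2-1}}-\dfrac{P(u)}{u}\right),&u>1.
\end{cases}$$
On the other hand,
$$u^nK(u)=\frac{a_n}{n-1}\,u^{n-1}\quad(u\le1),\qquad
u^nK(u)=\frac{2m}{n-1}\,u^{n-1}P(u)\quad(u\ge1).$$
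This function is locally absolutely continuous, and differentiation gives
$$(u^nK(u))'=-u^{n-1}\psi(u)\qquad(u\ne1).$$
Writing $b^{-n}K(r/b)=r^{-n}u^nK(u)$ with $u=r/b$, we get
\begin{equation}\label{pointwise}
\frac{\partial}{\partial b}\left(\frac1{b^n}K\Big(\frac rb\Big)\right)
=\frac1{b^{n+1}}\,\psi\Big(\frac rb\Big).
\end{equation}

The function $\Psi_b$ does not change sign on any unit tangent sphere, and
$0\le\psi(u)\le Cu^{-n}(u^2-1)^{-1/2}$ for $u>1$. The area of $\partial B_s$ is
continuous in $s$ and is $O(s^{n-1})$ as $s\to0$. Hence $\Psi_b$ is integrable on
$SB_R$ under either hypothesis. For $0<b_1<b_2$ the same bounds give
$$\int_{b_1}^{b_2}\frac{|\psi(r/b)|}{b^{n+1}}\,db\le\frac{C(n,b_1,b_2)}{r(1+r)^n}.$$
Finally, $J_R$ is finite by \eqref{K2}. The lemma follows by integrating
\eqref{pointwise} over $[b_1,b_2]\times B_R$ and applying Fubini's theorem.
\end{proof}

\begin{theorem}\label{mono} (Thm.~\ref{A})
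Suppose that \eqref{finite} holds. Then $I(t)$ is nondecreasing and tends to $1$ as
$t\to0$. It is strictly increasing unless $M$ is isometric to $\R^n$.
\end{theorem}

\begin{proof}
Write $J=J_\infty$ and $G_b(\xi)=\int_{\R}\Psi_b(\dot\gamma_\xi(s))\,ds$. By Lemma
\ref{chord}, $G_b\ge0$ almost everywhere. By \eqref{Jprime} and \eqref{santalo},
\begin{equation}\label{Jmono}
J'(b)=\frac1{b^n}\int_{SM}w\,G_b\,d\mu\ge0
\end{equation}
for almost every $b$. So $J$ is nondecreasing.

We now express $I$ as an average of $J$. By the definition of $K$,
\begin{equation}\label{Jform}
(n-1)\,b^{n-1}J(b)=\int_{\{r\sin\alpha<b\}}\frac{\sin\alpha}{r}\,d\mu.
\end{equation}
Let $\chi(s)=(1+s^2)^{-(n+1)/2}$. The substitution $y=\cot\alpha$ gives
$$\int_0^\pi\chi(u\sin\alpha)\sin^{n-1}\alpha\,d\alpha
=\int_{\R}\frac{dy}{(1+u^2+y^2)^{(n+1)/2}}.$$
The right side is a constant multiple of $(1+u^2)^{-n/2}$. Evaluating at $u=0$, we
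find
\begin{equation}\label{chi}
\int_{S^{n-1}}\chi(u\sin\alpha)\sin\alpha\,d\sigma=a_n(1+u^2)^{-n/2}.
\end{equation}
Put $b=ts$ in \eqref{Jform}, multiply by $|\chi'(s)|$ and integrate over $s>0$. By
Tonelli's theorem and \eqref{chi},
\begin{align*}
(n-1)\,t^{n-1}\int_0^\infty J(ts)\,s^{n-1}|\chi'(s)|\,ds
&=\int_{SM}\chi\Big(\frac{r\sin\alpha}{t}\Big)\frac{\sin\alpha}{r}\,d\mu\\
&=a_nt^n\int_M\frac{dv}{r(t^2+r^2)^{n/2}}.
\end{align*}
That is,
\begin{equation}\label{average}
I(t)=\frac{n-1}{a_n\kappa_n}\int_0^\infty J(ts)\,s^{n-1}|\chi'(s)|\,ds.
\end{equation}
Hence $I$ is nondecreasing.

Given $\varepsilon>0$, choose $\delta>0$ such that for $s\le\delta$ the ratio of
the area of $\partial B_s$ to $n\omega_ns^{n-1}$ lies between $1-\varepsilon$ and
$1+\varepsilon$. The contribution of $M\setminus B_\delta$ to $I(t)$ is at most
$\kappa_n^{-1}t\int_{M\setminus B_\delta}r^{-n-1}dv$, which tends to $0$ with $t$.
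The same is true in $\R^n$, where $I\equiv1$. It follows that $I(t)\to1$ as
$t\to0$.

Now suppose that $I(t_1)=I(t_2)$ for some $t_1<t_2$. Since $J$ is continuous and
nondecreasing, \eqref{average} shows that $J(t_1s)=J(t_2s)$ for all $s>0$. Thus $J$
is constant. By \eqref{Jmono} and the positivity of $w$, there is a countable dense
set $Z\subset(0,\infty)$ such that almost every $\xi\in SM$ satisfies $G_b(\xi)=0$
for all $b\in Z$. Fix such a $\xi$ with $\alpha(\xi)\notin\{0,\pi/2,\pi\}$, and let
$b_0>0$ be the minimum of $r$ on $\gamma_\xi$.

If $b\in Z$ and $b<b_0$, then $\Psi_b$ is continuous and nonnegative along
$\gamma_\xi$, so it vanishes there. By \eqref{signs}, $r\sin\alpha\ge b$ along
$\gamma_\xi$.

If $b\in Z$ and $b>b_0$, then \eqref{chordineq} with $R=\infty$ shows that $Q_b$
vanishes on $\gamma_\xi\cap\{r>b\}$. By \eqref{signs}, $r\sin\alpha\le b$ there. The
same bound is trivial where $r\le b$.

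Since $Z$ is dense, $r\sin\alpha\equiv b_0$ along $\gamma_\xi$. The smooth function
$y(s)=r^2(\gamma_\xi(s))$ therefore satisfies
$$\dot y^2=4r^2\cos^2\alpha=4(y-b_0^2),$$
and so $\dot y(\ddot y-2)=0$. As $\dot y(0)\ne0$, we obtain
$(\nabla^2r^2)(\xi,\xi)=\ddot y(0)=2$. This holds for almost every $\xi$, so
$\nabla^2r^2=2g$ by continuity.

In polar coordinates $g=dr^2+g_r$ about $p$, this equation reads
$\partial_rg_r=2g_r/r$. Hence $r^{-2}g_r$ is independent of $r$ and equals its limit
at $r=0$, the round metric. Thus $\exp_p$ is an isometry from $\R^n$ onto $M$.
\end{proof}

\section{Application to the volume of geodesic balls}\label{sec3}

We turn to Theorems \ref{C} and \ref{B}. Since \eqref{finite} is not known in
advance, we first work with $J_R$ for finite $R$. The device of differentiating a
truncated weighted volume in its scale parameter is used for shrinkers, with a
Gaussian weight, by Ding and Xin \cite{DX} and by Cheng and Zhou \cite{CZ}. Put
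$$W(R)=\int_{B_R}\frac{dv}{r},$$
which is finite because $n\ge2$.

\begin{theorem}\label{relative} (Thm.~\ref{C})
There is a constant $C(n)$ such that
$$\frac{V(b)}{b^n}\le C(n)\,\frac{V(R)}{R^n}\qquad\text{for all }0<b\le R<\infty.$$
\end{theorem}

\begin{proof}
For $b\ge R/2$ the inequality holds with the constant $2^n$, so let $b\le R/2$. The
constants $C_i$ below depend only on $n$.

A chord of $B_R$ that meets $B_b$ spends time at least $2b$ in $B_{2b}$, since
$|\dot r|\le1$. Also $2\arcsin(b/R)\le\pi b/R$. By Lemma \ref{chord}, every chord
$\gamma$ of $B_R$ avoiding $p$ therefore satisfies
$$\int_\gamma\Big(\Psi_b+\frac{\pi}{2R}\,\mathbf 1_{\{r<2b\}}\Big)\,ds\ge0.$$
By \eqref{santalo},
$$\int_{SB_R}\Psi_b\,d\mu\ge-\frac{\pi n\omega_n}{2R}\,V(2b).$$
Since $B_{2b}\subset B_R$, the lower bound in \eqref{K2} gives
$V(2b)\le C_1b^nJ_R(b)$. Lemma \ref{derivative} then yields
$$J_R'(b)\ge-\frac{C_2}{R}\,J_R(b)\qquad\text{for almost every }b\in(0,R/2].$$
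Thus $e^{C_2b/R}J_R(b)$ is nondecreasing on $(0,R/2]$, and
\begin{equation}\label{almost}
J_R(b)\le e^{C_2/2}J_R(R/2).
\end{equation}
By \eqref{K1},
$$J_R(b)\ge\frac{a_n}{n-1}\,\frac{W(b)}{b^{n-1}},\qquad
J_R(R/2)\le\frac{a_n}{n-1}\,\frac{W(R)}{(R/2)^{n-1}}.$$
Together with \eqref{almost}, these give
\begin{equation}\label{Wratio}
W(b)\le C_3\Big(\frac bR\Big)^{n-1}W(R)\qquad\text{for }0<b\le R/2.
\end{equation}

Choose $\varepsilon=\varepsilon(n)\in(0,1/2]$ with $C_3\varepsilon^{n-1}\le1/2$.
Then
$$W(R)\le W(\varepsilon R)+\frac{V(R)}{\varepsilon R}
\le\frac12W(R)+\frac{V(R)}{\varepsilon R},$$
so $W(R)\le2V(R)/(\varepsilon R)$. Using \eqref{Wratio} once more, we conclude that
$$V(b)\le b\,W(b)\le\frac{2C_3}{\varepsilon}\Big(\frac bR\Big)^nV(R).$$
\end{proof}

To pass from $I$ to $V$ we need Karamata's Tauberian theorem for the Stieltjes
transform \cite[Theorem 1.7.4]{BGT}, in the following form. Let $U$ be continuous
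and nondecreasing on $[0,\infty)$ with $U(0)=0$, and let $0<a<q$ and
$0<\ell<\infty$. Then
\begin{equation}\label{karamata}
\lim_{x\to\infty}x^a\int_0^\infty\frac{dU(y)}{(x+y)^q}=\ell
\quad\Longrightarrow\quad
\lim_{y\to\infty}\frac{U(y)}{y^{q-a}}
=\frac{\ell\,\Gamma(q)}{\Gamma(a)\Gamma(q-a+1)}.
\end{equation}

\begin{theorem}\label{growth} (Thm.~\ref{B})
The limit $\nu(M)=\lim_{R\to\infty}V(R)/(\omega_nR^n)$ exists and lies in
$[1,\infty]$. It equals $1$ if and only if $M$ is isometric to $\R^n$.
\end{theorem}

\begin{proof}
If $\liminf_{R\to\infty}V(R)/R^n=\infty$, there is nothing to prove. Otherwise we
apply Theorem \ref{relative} along a sequence $R\to\infty$ on which $V(R)/R^n$ is
bounded. We obtain $\Lambda<\infty$ such that
$$V(b)\le\Lambda\,\omega_nb^n\qquad\text{for all }b>0.$$
The integrand of $I(t)$ is a positive decreasing function of $r$, so its superlevel
sets are balls about $p$. Comparing their volumes with those in $\R^n$, we get
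$I(t)\le\Lambda$ for all $t$. In particular \eqref{finite} holds. By Theorem
\ref{mono}, the limit
$$\nu=\lim_{t\to\infty}I(t)$$
exists and lies in $[1,\Lambda]$, and $\nu=1$ if and only if $M$ is isometric to
$\R^n$.

It remains to identify $\nu$ with the volume ratio. Let $U(y)=W(\sqrt y)$. Then
$$x^{1/2}\int_0^\infty\frac{dU(y)}{(x+y)^{n/2}}=\kappa_nI(\sqrt x)
\longrightarrow\kappa_n\nu\qquad\text{as }x\to\infty.$$
By \eqref{karamata} with $q=n/2$ and $a=1/2$, the quotient $W(R)/R^{n-1}$ converges
to $\nu$ times a constant depending only on $n$. The case $M=\R^n$ shows that this
constant is $n\omega_n/(n-1)$. Finally,
$$V(R)=\int_0^Rs\,dW(s)=R\,W(R)-\int_0^RW(s)\,ds,$$
and therefore
$$\lim_{R\to\infty}\frac{V(R)}{R^n}
=\nu\,\frac{n\omega_n}{n-1}\Big(1-\frac1n\Big)=\nu\,\omega_n.$$
\end{proof}

\begin{remark}
By the triangle inequality, $\nu(M)$ does not depend on $p$. Every value in
$[1,\infty]$ occurs. Indeed, let $g=dr^2+f(r)^2g_{S^{n-1}}$, where $f$ is smooth and
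convex, $f(r)=r$ near $0$, and $f'(r)\to\lambda\in[1,\infty]$. This metric on $\R^n$
has nonpositive curvature, and $\nu=\lambda^{n-1}$.
\end{remark}

\begin{remark}
The constant in Theorem \ref{relative} cannot be $1$. If $p$ is a point of positive
curvature in the universal cover of one of Gulliver's examples \cite{Gul}, then
$V(R)<\omega_nR^n$ for small $R$, whereas $V(b)/b^n\to\omega_n$ as $b\to0$.
\end{remark}

\section{Application to asymptotically Euclidean manifolds}

The ratio $\nu(M)$ depends only on distances and volumes at large scales. So the
equality case of Theorem \ref{growth} applies when nothing is known about the
derivatives of the metric.

\begin{theorem}\label{AE} (Thm.~\ref{D})
Let $(M^n,g)$, $n\ge3$, be a complete $C^0$-asymptotically Euclidean manifold
without conjugate points. Then $M$ is isometric to $\R^n$.
\end{theorem}

\begin{proof}
We first show that $M$ is simply connected. Since $n\ge3$, the domain $E$ is simply
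connected. Its preimage in the universal cover $\widetilde M$ is thus a disjoint
union of copies of $E$, one for each element of $\pi_1(M)$. Each copy is closed and
noncompact and has compact boundary, so two copies would give $\widetilde M$ at least
two ends. But $\widetilde M$ is diffeomorphic to $\R^n$ by the Cartan--Hadamard
theorem. Hence $\pi_1(M)$ is trivial.

Take $p\in\partial E$. Given $\varepsilon>0$, choose $\rho>1$ such that
$$(1+\varepsilon)^{-2}g_{\R^n}\le g\le(1+\varepsilon)^2g_{\R^n}
\qquad\text{on }\{|x|\ge\rho\}.$$
Any path from $p$ to a point $x$ with $|x|>\rho$ ends with an arc in
$\{|x|\ge\rho\}$ that starts on $\{|x|=\rho\}$. So
$r(x)\ge(|x|-\rho)/(1+\varepsilon)$. The set $M\setminus\{|x|>\rho\}$ is compact, and
$$V(R)\le\Vol\big(M\setminus\{|x|>\rho\}\big)
+(1+\varepsilon)^n\,\omega_n\big(\rho+(1+\varepsilon)R\big)^n.$$
Thus $\nu(M)\le(1+\varepsilon)^{2n}$ for every $\varepsilon>0$. By Theorem
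\ref{growth}, $\nu(M)=1$ and $M$ is isometric to $\R^n$.
\end{proof}

\begin{remark}
The upper bound on $g$ was used only to estimate volumes. The same proof shows that
a complete metric $g$ on $\R^n$, $n\ge2$, without conjugate points is flat provided
that $g\ge(1-o(1))\,g_{\R^n}$ as $|x|\to\infty$ and
$$\liminf_{R\to\infty}\frac{\Vol_g\{|x|<R\}}{\omega_nR^n}\le1.$$
For $n=2$ this also follows from \cite{BE}.
\end{remark}

\end{document}
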